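# Random Partitions of Symmetric Spaces: Sharp bounds in the dimension and the rank

Claude

*Autonomous unpublished manuscript*

### Abstract

Random partitions into cells of bounded diameter are a basic tool for clustering and for extending functions on a metric space. Their best possible quality is measured by the separation modulus. Its order of growth is known for many normed spaces, but for symmetric spaces of higher rank, such as the manifold of covariance matrices, it was only known to be finite. We determine it, up to universal constants, for every simply connected symmetric space of nonpositive curvature. If the space has dimension $n$ and its irreducible non-Euclidean factors have ranks $r_1,\dots,r_k$, the modulus is of order $(n+r_1^3+\dots+r_k^3)^{1/2}$. The upper bound comes from explicit smoothing kernels whose square roots vary slowly, and the lower bound from an algebraic obstruction at large scales. As a consequence, Banach-valued Lipschitz maps extend from arbitrary subsets with loss $O(n^{3/4})$, and with loss $O(\sqrt n)$ in hyperbolic spaces. For $p\times p$ positive definite matrices the modulus is of order $p^{3/2}$ under both the affine-invariant and the Thompson metric, and we find its order for all the Schatten metrics.

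## 1 Introduction

Many constructions in metric geometry begin by cutting a space into small pieces. Any fixed way of doing so separates some pairs of nearby points, and so the partition is drawn at random, with the requirement that each pair be separated with probability at most proportional to its distance. The best constant of proportionality, taken over all scales, is the separation modulus. It was introduced for the design of approximation algorithms (Bartal, 1996), and it controls the loss incurred when a Lipschitz map into a Banach space is extended from a subset (Lee and Naor, 2005).

For normed spaces, the dependence of the modulus on the dimension has been studied in detail. It is of order $\sqrt n$ for $n$-dimensional Euclidean space (Charikar et al., 1998), and Naor (2021) evaluated it, up to lower order factors, for all norms with enough symmetries, including the unitarily invariant matrix norms. Much less is known about the curved counterparts of these spaces. Symmetric spaces of nonpositive curvature have finite Nagata dimension (Lang and Schlichenmaier, 2005), and this implies that their modulus is finite (Naor and Silberman, 2011; see also Jung et al., 2026, and Aliaga and Medina, 2026). These arguments do not identify its order of growth. For Lipschitz extension in hyperbolic space, Brudnyi and Shvartsman (1997) gave a bound exponential in $n$. The later method of Brudnyi and Brudnyi (2007) rests on doubling measures, and gives bounds that are at least linear in $n$.

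In this paper, we find the order of the separation modulus for all these spaces. The Euclidean order $\sqrt n$ persists when the irreducible factors have bounded rank, despite the exponential growth of volume. It fails in general, because an irreducible factor of rank $r$ contributes a term $r^{3/2}$ that cannot be seen in any tangent space or flat. The main example is the manifold of positive definite matrices with its affine-invariant metric, which is widely used for averaging and interpolating covariances (see, e.g., Pennec et al., 2006; Dryden et al., 2009).

For the upper bound, we attach to each point a probability density, and compare densities through their square roots. The passage from such densities to partitions is the correlated sampling of Kleinberg and Tardos (2002). It was combined with the Hellinger distance by Barak et al. (2008), and products of trigonometric densities were used for Euclidean partitions by Kindler et al. (2008) and Alon and Klartag (2009). Slowly varying functions supported in balls of a fixed amenable Lie group were constructed by Tessera (2011), and the idea of moving towards a chamber at infinity appears in Lang and Schlichenmaier (2005). What is new here is a dyadic construction that has the optimal dependence on the rank at every scale. For the lower bound, we describe large distances by degrees of polynomials, in the spirit of the relation between symmetric spaces and buildings (Kleiner and Leeb, 1997). We then show that the cells of any good partition generate modules with many exact symmetries.

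Section 2 introduces the modulus and the spaces under study. Section 3 presents the kernels, the obstruction and the main theorem. Section 4 treats several metrics on covariance matrices, and Section 5 discusses what remains open. All proofs are collected in the Appendix.

## 2 Symmetric Spaces and Their Partitions

Throughout, $C$ denotes a positive universal constant whose value may change. We write $a\asymp b$ if $a\le Cb$ and $b\le Ca$. The Frobenius and operator norms are $\|\cdot\|_F$ and $\|\cdot\|_{\rm op}$. Products of metric spaces carry the metric $(\sum_i d_i^2)^{1/2}$.

### 2.1 The separation modulus

Let $(X,d)$ be a metric space. Given a random partition of $X$, we write $x\sim y$ for the event that $x$ and $y$ lie in the same cell, and we assume that these events are measurable. The *separation modulus* $\mathrm{SEP}(X)$ is the infimum of those $\sigma>0$ such that, for every $\Delta>0$, there is a random partition whose cells have diameter at most $\Delta$ and for which
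$$
\mathbb P(x\not\sim y)\le\frac{\sigma\,d(x,y)}{\Delta},\qquad x,y\in X.
$$
The partitions constructed below have countably many Borel cells.

The *Lipschitz extension modulus* $e(X)$ is the infimum of those $L$ such that every $1$-Lipschitz map from a subset of $X$ into any Banach space has an $L$-Lipschitz extension to $X$. Both moduli are unchanged when the metric is multiplied by a constant, and neither increases on passing to a subset.

### 2.2 Two families of model spaces

Let $\mathcal P_p$ be the set of real $p\times p$ positive definite matrices, and let $\mathcal P_p^1$ consist of those with determinant one. For $1\le q\le\infty$ and invertible matrices $g,h$, set
$$
d_q(gg^T,hh^T)=\big\|\log \mathrm{sv}(g^{-1}h)\big\|_{\ell_q},
$$
where $\mathrm{sv}(\cdot)$ is the vector of singular values in decreasing order. Each $d_q$ is a metric that is invariant under congruences (Bhatia, 2007, Chapter 6). Up to a factor of two, $d_2$ is the affine-invariant Riemannian metric and $d_\infty$ is the Thompson metric. Unless stated otherwise we use $d_2$.

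The second family consists of the spaces
$$
\mathcal X_{p,m}=\{gg^T:g\in G_{p,m}\}\subset\mathcal P_{2p+m},
$$
where $G_{p,m}\cong SO_0(p,p+m)$ is the identity component of the group of matrices satisfying
$$
g^TQg=Q,\qquad Q=\begin{pmatrix}0&0&I_p\\0&I_m&0\\I_p&0&0\end{pmatrix}.
$$
This is a totally geodesic submanifold (Bridson and Haefliger, 1999, Chapter II.10). For $p=1$ it is real hyperbolic space.

A simply connected symmetric space of nonpositive curvature decomposes as
$$
X=\mathbb R^{n_0}\times X_1\times\dots\times X_k,\tag{1}
$$
where each $X_i$ is irreducible and of noncompact type (Helgason, 1978). We write $n_i$ and $r_i$ for the dimension and the rank of $X_i$, and $n\ge1$ for the dimension of $X$. The metric on each factor may be scaled arbitrarily. The following consequence of Cartan's classification reduces our problem to the model spaces.

**Proposition 2.1.** *Let $X_i$ be as in (1). The following hold up to a rescaling of the metrics.*

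1. *$X_i$ embeds isometrically in $\mathcal P_p$ or in $\mathcal X_{p,m}$, where $p\ge2$ is a power of two, $p\le Cr_i$ and $pm\le Cn_i$.*
2. *If $r_i\ge9$, then $\mathcal P^1_{r_i}$ embeds isometrically in $X_i$.*

## 3 Smoothing and Separation

### 3.1 Root kernels

Let $X$ be a metric space whose closed balls are compact, and let $\mu$ be a Radon measure on $X$ with full support. A *root kernel* is a continuous function $(x,z)\mapsto\psi_x(z)\ge0$ with $\|\psi_x\|_{L^2(\mu)}=1$ for every $x$. Thus $\psi_x^2$ is a probability density attached to $x$. We want this density to stay near $x$ and to change slowly with $x$.

**Condition 3.1** (with constant $K$). For every $s>0$ there is a root kernel such that, for all $x,y,z\in X$,

1. $\psi_x(z)=0$ if $d(x,z)>Ks$;
2. $\|\psi_x-\psi_y\|_{L^2(\mu)}\le d(x,y)/s$.

Since all bandwidths $s$ are involved, the condition is unaffected by rescaling the metric. Its consequences are as follows.

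**Proposition 3.2.**

1. *If $X$ satisfies Condition 3.1 with constant $K$, then $\mathrm{SEP}(X)\le4K$ and $e(X)\le C(K+1)$.*
2. *If finitely many spaces satisfy Condition 3.1 with constants $K_i$, then their product satisfies it with constant $(\sum_iK_i^2)^{1/2}$.*
3. *The real line satisfies Condition 3.1 with constant $\pi/2$.*

The second statement is the reason for working with square roots. Independent sources of variation add in squares, whereas the triangle inequality for the densities themselves would add them linearly.

### 3.2 Root kernels on the model spaces

The obvious kernel is a function of $d(x,z)$. In an irreducible space of noncompact type, however, the Laplacian has a spectral gap, and no such kernel satisfies Condition 3.1 (2) when $s$ is large. We therefore give up invariance under rotations and keep only invariance under a triangular group.

In $\mathcal P_p$, the density attached to the identity is that of $bb^T$, where $b$ is a random upper triangular matrix. The logarithms of consecutive diagonal entries of $b$ are separated by gaps that are of order $s$ on average. These gaps shrink the effect of perturbations above the diagonal. The remaining entries are randomised in dyadic blocks, with a width adapted to the size of the block.

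**Proposition 3.3.** *Let $p\ge2$ be a power of two, and let $m\ge0$.*

1. *For every $s>0$ there is a root kernel on $\mathcal P_p$ such that $\psi_x(z)=0$ whenever $d_\infty(x,z)>Cps$, and $\|\psi_x-\psi_y\|_{L^2}\le d_2(x,y)/s$. In particular, $\mathcal P_p$ satisfies Condition 3.1 with constant $Cp^{3/2}$.*
2. *$\mathcal X_{p,m}$ satisfies Condition 3.1 with constant $C(p^3+pm)^{1/2}$.*

The factor $p^{3/2}$ is the order of the Euclidean length of $(p,p-1,\dots,1)$, and is the cost of keeping all the gaps open at once.

### 3.3 An obstruction at large scales

One might suspect that this cost is an artefact of triangular coordinates. The next result shows that every random partition must pay it.

**Proposition 3.4.**

1. *Every connected $n$-dimensional Riemannian manifold has separation modulus at least $\sqrt n/8$.*
2. *Let $p_1,\dots,p_k\ge2$, and let $Y$ be the product of the spaces $(\mathcal P^1_{p_j},c_jd_2)$, with arbitrary $c_j>0$. Then*
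$$
\mathrm{SEP}(Y)\ge\frac2{27}\Big(\sum_jp_j^3\Big)^{1/2}.
$$

The first part is essentially the Euclidean bound of Charikar et al. (1998), and we include a short proof. The mechanism behind the second is already visible for $3\times3$ matrices. Let $E_{ij}$ denote the matrix units, and let $t$ be large. A kernel that is insensitive to $I+t^aE_{12}$ and to $I+t^bE_{23}$ should also be insensitive to their commutator $I+t^{a+b}E_{13}$, so the exponents add. For $p\times p$ matrices, the errors in such an approximate argument would accumulate. The proof avoids this by replacing a cell with a module over a polynomial ring, for which the invariance is exact.

### 3.4 The order of the separation modulus

Combining these results gives our main theorem.

**Theorem 3.5.** *For every space $X$ of the form (1),*
$$
\mathrm{SEP}(X)\asymp\Big(n+\sum_{i=1}^kr_i^3\Big)^{1/2},
$$
*with universal constants.*

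The first term is forced at small scales, where $X$ looks Euclidean, and the second at large scales. Part of the content of the theorem is that the intermediate scales cost nothing more. Notice that the second term depends on the ranks of the individual factors. A product of $r$ hyperbolic planes and the space $\mathcal P^1_{r+1}$ both have rank $r$, but their moduli are of order $r^{1/2}$ and $r^{3/2}$.

**Corollary 3.6.** *For every space $X$ of the form (1),*
$$
e(X)\le C\Big(n+\sum_{i=1}^kr_i^3\Big)^{1/2}\le Cn^{3/4}.
$$
*In particular, $e(X)\le C\sqrt n$ for real, complex and quaternionic hyperbolic spaces, and for all their products.*

## 4 Application to Covariance Matrices

Theorem 3.5 allows us to compare the metrics in common use on covariance matrices. The log-Euclidean metric (Arsigny et al., 2007) and the square root metric (Dryden et al., 2009) identify $\mathcal P_p$ with an open convex subset of a Euclidean space of dimension $p(p+1)/2$. For both, the separation modulus is of order $p$. For the affine-invariant metric it is of order $p^{3/2}$, so invariance under all changes of basis costs a factor of order $\sqrt p$.

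The metrics $d_q$ with $q\ne2$ are not Riemannian, but the same kernels and the same modules determine their moduli.

**Theorem 4.1.** *For $p\ge2$ and $1\le q\le\infty$,*
$$
\mathrm{SEP}(\mathcal P_p,d_q)\asymp p^{1+\max\{1/2,\,1/q\}},
$$
*with universal constants. The same upper bound holds for $e(\mathcal P_p,d_q)$.*

The tangent spaces of $(\mathcal P_p,d_q)$ carry the Schatten $q$-norm. On $p\times p$ matrices, that norm has separation modulus $p^{1/2+\max\{1/2,1/q\}+o(1)}$ (Naor, 2021). Curvature therefore raises the exponent by exactly $1/2$ for every $q$.

## 5 Discussion

We have shown that the order of the separation modulus of a nonpositively curved symmetric space is determined by its dimension and by the ranks of its irreducible factors. The optimal partitions are explicit. On the model spaces, they are sampled from densities under which suitable triangular coordinates are independent and bounded. By Propositions 3.2 and 3.4, the constants in Condition 3.1 given by Proposition 3.3 are also of optimal order.

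For Lipschitz extension we obtain only an upper bound, and we do not claim that Corollary 3.6 is sharp. Determining the order of $e(X)$ is a long-standing problem even for Euclidean space (Naor, 2021). It would be interesting to know whether the rank affects extension as strongly as it affects separation. Another natural question concerns homogeneous Hadamard manifolds that are not symmetric. These also carry simply transitive solvable groups, so both of our arguments have a starting point there.

## Appendix A: Triangular Coordinates

We record here the coordinates in which the kernels are defined. Let $p=2^J$, and let $B$ be the group of upper triangular $p\times p$ matrices with positive diagonal. The map $b\mapsto bb^T$ is a diffeomorphism from $B$ onto $\mathcal P_p$.

For $1\le j\le J$, split $\{1,\dots,p\}$ into consecutive blocks of length $2^j$. Let $\mathfrak u_j$ be the space of matrices supported on the positions $(a,a')$ with $a$ in the first half and $a'$ in the second half of the same block. The product of any two elements of $\mathfrak u_j$ is zero. By induction on $J$, every $b\in B$ has a unique factorisation
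$$
b=e^H(I+Y_1)\cdots(I+Y_J),\qquad H\text{ diagonal},\quad Y_j\in\mathfrak u_j.
$$
Write $h_j=e^H(I+Y_1)\cdots(I+Y_{j-1})$. This matrix is block diagonal with blocks of length $2^{j-1}$, so conjugation by it preserves $\mathfrak u_j$.

For $\mathcal X_{p,m}$, let $Y\in\mathbb R^{p\times m}$, let $Z$ be a skew-symmetric $p\times p$ matrix, and put
$$
\iota(b)=\begin{pmatrix}b&0&0\\0&I&0\\0&0&b^{-T}\end{pmatrix},\quad
v(Y)=\exp\begin{pmatrix}0&Y&0\\0&0&-Y^T\\0&0&0\end{pmatrix},\quad
z(Z)=\begin{pmatrix}I&0&Z\\0&I&0\\0&0&I\end{pmatrix}.
$$
The products $g=\iota(b)v(Y)z(Z)$ form the solvable factor $B'$ of an Iwasawa decomposition of $G_{p,m}$. Hence $g\mapsto gg^T$ is a diffeomorphism from $B'$ onto $\mathcal X_{p,m}$. As coordinates for $Z$ we use its entries above the diagonal.

Direct multiplication gives the following table. Coordinates that are not mentioned are unchanged, and the first two rows apply to $B'$ through $\iota$.

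| Left multiplication by | Effect on the coordinates |
|---|---|
| $e^V$, with $V$ diagonal | $H\mapsto H+V$ |
| $I+V$, with $V\in\mathfrak u_j$ | $Y_j\mapsto Y_j+h_j^{-1}Vh_j$ |
| $v(V)$, with $V'=b^{-1}V$ | $Y\mapsto Y+V'$ and $Z\mapsto Z+\frac12(YV'^T-V'Y^T)$ |
| $z(V)$ | $Z\mapsto Z+b^{-1}Vb^{-T}$ |

Each of these maps has Jacobian one, and the listed elements generate the group. Lebesgue measure in these coordinates is therefore a left Haar measure.

If $g(\tau)$ is a curve in $B$ or $B'$ and $V=g^{-1}\dot g$, then $gg^T$ has speed $\|(V+V^T)/2\|_F$. The matrix $V$ is triangular, after reversing the last $p$ coordinates in the case of $B'$. Consequently
$$
2^{-1/2}\|V\|_F\le\|(V+V^T)/2\|_F\le\|V\|_F.\tag{2}
$$

## Appendix B: Technical Results and Proofs

For $w>0$, let $\phi_w(x)=w^{-1/2}\cos(\pi x/2w)$ on $[-w,w]$, and $\phi_w=0$ elsewhere. Then $\int\phi_w^2=1$, $\int\phi_w\phi_w'=0$ and $\int(\phi_w')^2=\pi^2/4w^2$. Hence, for every $\xi\in\mathbb R^N$,
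$$
\big\|\langle\xi,\nabla\rangle\,\phi_w^{\otimes N}\big\|_{L^2(\mathbb R^N)}=\frac{\pi|\xi|}{2w}.\tag{3}
$$

**Proof of Proposition 2.1.** We use the Karpelevich–Mostow theorem (Mostow, 1955): a connected semisimple subgroup of a connected semisimple linear group has a totally geodesic orbit in the symmetric space of the latter. For a noncompact simple subgroup, this orbit is a rescaled copy of the subgroup's own symmetric space. Totally geodesic embeddings between these spaces preserve distances.

By Cartan's classification (Helgason, 1978, Chapter X), an irreducible space of rank $r$ is associated with a group in one of the following lists.

(a) $SL_{r+1}(\mathbb F)$ for $\mathbb F=\mathbb R,\mathbb C,\mathbb H$; $Sp_{2r}(\mathbb R)$ and $Sp_{2r}(\mathbb C)$; $SO_N(\mathbb C)$ and $SO^*(2N)$ with $\lfloor N/2\rfloor=r$.

(b) $SO(r,r')$, $SU(r,r')$ and $Sp(r,r')$ with $r'\ge r$. The space has dimension $\beta rr'$, with $\beta=1,2,4$ respectively.

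(c) Finitely many exceptional groups, all of rank at most $8$.

The groups in (a) and (c) have nontrivial real representations of dimension $p\le Cr$, which give embeddings in $\mathcal P_p$. The groups in (b) lie in $SO(\beta r,\beta r')$, which gives embeddings in $\mathcal X_{p,m}$ with $p=\beta r$ and $pm\le4\beta rr'$. Rounding $p$ up to a power of two proves the first statement.

If $r\ge9$, the group is in (a) or (b), and it contains $SL_r(\mathbb R)$. This is clear for $SL_{r+1}(\mathbb F)$. The other groups preserve a form of Witt index $r$, and $SL_r(\mathbb R)$ acts on a dual pair of maximal isotropic subspaces. ∎

**Proof of Proposition 3.2.** We first construct the partition. Given $\Delta$, take the kernel with $s=\Delta/2K$, and set
$$
A_x=\{(z,u):0<u<\psi_x(z)^2\}.
$$
This is a bounded open subset of $X\times(0,\infty)$, of measure one under $\mu\otimes du$. Let points $(z,u)$ arrive in time as a Poisson process with intensity $\mu\otimes du$ per unit time. Almost surely, the arrival times are distinct, every nonempty open set receives a point, and every bounded set receives finitely many points in bounded time. On this event, assign each $x$ to the first point that falls in $A_x$, and group the elements of $X$ according to their assigned points.

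There are countably many cells, and they are Borel. Each lies in a ball of radius $Ks$, so its diameter is at most $\Delta$. Moreover, $x\sim y$ if the first point in $A_x\cup A_y$ lies in $A_x\cap A_y$. By the Cauchy–Schwarz inequality,
$$
\mathbb P(x\not\sim y)\le\|\psi_x^2-\psi_y^2\|_{L^1}\le2\|\psi_x-\psi_y\|_{L^2}\le\frac{4K\,d(x,y)}{\Delta}.
$$

For the extension bound we follow the Whitney-type scheme of Lee and Naor (2005). Let $f$ be $1$-Lipschitz on a set $S$, which we may take closed and nonempty, and write $\delta(x)=d(x,S)$. Using a countable dense subset of $S$, choose a Borel map $\varpi:X\to S$ with $d(z,\varpi z)\le2\delta(z)$. For $k\in\mathbb Z$, let $\psi^k$ be the kernel with $Ks=2^k$, and define
$$
F_k(x)=\int f(\varpi z)\,\psi^k_x(z)^2\,d\mu(z),\qquad\chi_k(x)=\big(1-|\log_2\delta(x)-k|\big)_+.
$$
Set $F=f$ on $S$, and $F=\sum_k\chi_kF_k$ off $S$, where $\sum_k\chi_k=1$.

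Suppose that $\delta(x)>0$ and $d(x,y)\le\delta(x)/2$. At most four indices $k$ contribute to $F(x)$ or $F(y)$, and they satisfy $\delta(x)/4<2^k<3\delta(x)$. On the supports of the corresponding kernels, $\|f(\varpi z)-f(\varpi x)\|\le15\delta(x)$. Hence
$$
\|F_k(y)-f(\varpi x)\|\le15\delta(x),\qquad\|F_k(x)-F_k(y)\|\le120K\,d(x,y).
$$
Since $|\chi_k(x)-\chi_k(y)|\le3d(x,y)/\delta(x)$, we obtain $\|F(x)-F(y)\|\le C(K+1)d(x,y)$.

By symmetry, it remains to treat pairs with $\delta(x),\delta(y)\le2d(x,y)$. For these we combine $\|F(x)-f(\varpi x)\|\le15\delta(x)$, the same bound at $y$, and $d(\varpi x,\varpi y)\le9d(x,y)$. This proves the first statement.

For a product, take the tensor product of the kernels with a common bandwidth $s$. The support condition is immediate. With $a_i=\langle\psi_{x_i},\psi_{y_i}\rangle\in[0,1]$, we have
$$
\Big\|\bigotimes_i\psi_{x_i}-\bigotimes_i\psi_{y_i}\Big\|^2=2\Big(1-\prod_ia_i\Big)\le2\sum_i(1-a_i)\le\sum_i\frac{d_i(x_i,y_i)^2}{s^2}.
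$$
Finally, on the line take $\psi_x(z)=\phi_w(z-x)$ with $w=\pi s/2$, and use (3). ∎

**Proof of Proposition 3.3.** Fix $s>0$. It suffices to obtain the stated supports with Lipschitz constant $C/s$, since we may then replace $s$ by $Cs$.

*Choice of the parameters.* For $1\le j\le J$, set
$$
x_j=2^js,\qquad\varepsilon_j=\min\{x_j^{1/2},x_j^{-1/2}\},\qquad\theta=\min\{1,ps\}^{1/2},
$$
and define widths and gaps by
$$
w_j=2^{-j}\theta\varepsilon_j,\qquad\gamma_j=2\max\{0,\log x_j\}.
$$
Summing geometric series gives $\sum_j\varepsilon_j\le7\theta$ and $\sum_{x_j>1}x_j^{-1/2}\le7/2$. We also have $x_je^{-\gamma_j}=\varepsilon_j^2$, so that $e^{-\gamma_j}/w_j=\varepsilon_j/(\theta s)$. Together with $\log x\le x^{1/2}$, these facts yield
$$
\sum_j2^jw_j\le7\min\{1,ps\},\qquad\sum_j\frac{e^{-\gamma_j}}{w_j}\le\frac7s,\qquad\sum_j2^{-j}\gamma_j\le7s.\tag{4}
$$
For $1\le i<p$, define $j(i)$ by requiring $i/2^{j(i)-1}$ to be an odd integer. Each value $j$ occurs for $2^{-j}p$ indices $i$. Put
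$$
\alpha_p=2s,\qquad\alpha_i=\alpha_{i+1}+2s+\gamma_{j(i)}.
$$
By (4), $\alpha_1\le9ps$.

*The kernel.* In the coordinates of Appendix A, let $\Psi$ be the product of the following factors:

- $\phi_s(H_i-\alpha_i)$ for each diagonal entry $H_i$;
- $\phi_{w_j}$ evaluated at each free entry of $Y_j$;
- in the case of $B'$, also $\phi_w$ at each entry of $Y$, where $w=\min\{s,1\}$, and $\phi_{s\sqrt p}$ at each coordinate of $Z$.

Then $\Psi$ is nonnegative, Lipschitz, compactly supported and of unit $L^2$ norm. Transport Haar measure to the symmetric space, and set $\psi_{gg^T}(hh^T)=\Psi(g^{-1}h)$. This is a root kernel.

*The support.* On the support of $\Psi$ we have $s\le H_i\le10ps$. We also have $H_a-H_{a'}\ge\gamma_j$ for every position $(a,a')$ of $\mathfrak u_j$, since some $i$ with $j(i)=j$ satisfies $a\le i<a'$. Furthermore $\|Y_j\|_{\rm op}\le2^{j-1}w_j$ and $(I+Y_j)^{-1}=I-Y_j$. By (4), each product $(I+Y_1)\cdots(I+Y_j)$ and its inverse therefore have operator norm at most $e^{4\min\{1,ps\}}$. It follows that
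$$
\|b^{\pm1}\|_{\rm op}\le e^{14ps},\qquad\|b^{-1}\|_{\rm op}\le e^{4-s},\qquad\|h_j^{-1}Vh_j\|_F\le e^{8-\gamma_j}\|V\|_F\quad(V\in\mathfrak u_j).\tag{5}
$$
The first inequality gives $d_\infty(I,bb^T)\le14ps$. For $g=\iota(b)v(Y)z(Z)$, the triangle inequality and (2), applied along the one-parameter subgroups through $v(Y)$ and $z(Z)$, give
$$
d_2(I,gg^T)\le14ps\sqrt{2p}+\sqrt2\|Y\|_F+\|Z\|_F\le Cs(p^3+pm)^{1/2}.
$$

*The Lipschitz bound.* Since $\Psi$ is Lipschitz with compact support, the map $g\mapsto\Psi(g^{-1}\,\cdot)$ is continuously differentiable into $L^2$. Write $\partial_V\Psi$ for its derivative at the identity in the direction $V$, which is linear in $V$. By left invariance and (2), it is enough to prove
$$
\|\partial_V\Psi\|_{L^2}\le\frac Cs\|V\|_F,\tag{6}
$$
and then to integrate along geodesics.

We treat the four rows of the table in turn. In each row, the displacement of a group of coordinates does not depend on that group of coordinates. We may therefore integrate over that group first, and apply (3).

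For diagonal $V$, we obtain the bound $\pi\|V\|_F/2s$. For $V\in\mathfrak u_j$, (5) gives the bound $Ce^{-\gamma_j}\|V\|_F/w_j$. These coefficients sum over $j$ to at most $C/s$, by (4).

For the third row, note that under the density $\Psi^2$ the entries of $Y$ are independent, centred, bounded by $w$, and independent of $b$. Thus $\mathbb E(\|YV'^T\|_F^2\mid b)\le pw^2\|V'\|_F^2$. Using (5), the derivative has norm at most
$$
Ce^{-s}\Big(\frac1w+\frac{w\sqrt p}{s\sqrt p}\Big)\|V\|_F\le\frac Cs\|V\|_F.
$$
For the last row, (5) gives the bound $C\|V\|_F/(s\sqrt p)$. Decomposing a general element of the Lie algebra into these components proves (6). ∎

The lower bounds rest on two lemmas. We write $d_{\rm TV}(\xi,\xi')$ for the total variation distance between the laws of $\xi$ and $\xi'$, that is, the largest difference between the probabilities of an event.

**Lemma B.1.** *Let $\Gamma$ be a countable solvable group with identity $1$ and a left-invariant pseudometric $d_\Gamma$, and write $|\gamma|=d_\Gamma(1,\gamma)$. Suppose that there are maps $F_\nu:\Gamma\to X$ and numbers $\rho_\nu>0$ such that*
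$$
d(F_\nu\gamma,F_\nu\gamma')/\rho_\nu\to d_\Gamma(\gamma,\gamma')\quad\text{as }\nu\to\infty,\qquad\gamma,\gamma'\in\Gamma.
$$
*Then, for all $\sigma>\mathrm{SEP}(X)$ and $\Delta>0$, there is a random set $\mathcal C\subset\Gamma$ such that $1\in\mathcal C\subset\{\gamma:|\gamma|\le\Delta\}$ almost surely, and*
$$
d_{\rm TV}(\mathcal C,\gamma\mathcal C)\le\sigma|\gamma|/\Delta,\qquad\gamma\in\Gamma.
$$

*Proof.* The equivalence relations on $\Gamma$ form a compact metrisable subset of $\{0,1\}^{\Gamma\times\Gamma}$. Let $\mathcal M$ be the set of probability laws on this space such that, for all $\gamma,\gamma'$,
$$
\mathbb P(\gamma\not\sim\gamma')\le\sigma d_\Gamma(\gamma,\gamma')/\Delta,\qquad\mathbb P(\gamma\sim\gamma')=0\ \text{ if }d_\Gamma(\gamma,\gamma')>\Delta.
$$
This set is convex, weakly compact and invariant under left translations. To see that it is nonempty, pull back by $F_\nu$ a random partition of $X$ with parameters $\sigma$ and $\rho_\nu\Delta$, and take a weak limit point.

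Solvable groups are amenable, and an amenable group acting by continuous affine maps on a nonempty compact convex set has a fixed point (Day, 1961). So $\mathcal M$ contains an invariant law. Under this law, let $\mathcal C$ be the class of $1$. The class of $\gamma$ is distributed as $\gamma\mathcal C$, and it equals $\mathcal C$ unless $1\not\sim\gamma$. ∎

Let $\mathcal A=\mathbb Q[t,t^{-1}]$ and $\mathcal O=\mathbb Q[t^{-1}]$. The degree of a nonzero element of $\mathcal A$ is the largest exponent of $t$ occurring in it. Let $\Gamma_p$ be the group of upper triangular $p\times p$ matrices over $\mathcal A$ with diagonal $(t^{h_1},\dots,t^{h_p})$, where $h_i\in\mathbb Z$ and $\sum_i h_i=0$. It is countable and solvable.

For $\gamma\in\Gamma_p$, let $D_a(\gamma)$ be the largest degree of an $a\times a$ minor, with $D_0=0$. Put $\kappa(\gamma)=(D_a(\gamma)-D_{a-1}(\gamma))_{a=1}^p$. Substituting a number $\tau>1$ for $t$ gives a homomorphism $\gamma\mapsto\gamma(\tau)$ into $SL_p(\mathbb R)$. The product of the $a$ largest singular values of $\gamma(\tau)$ is the operator norm of its matrix of $a\times a$ minors. Therefore
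$$
\frac{\log\mathrm{sv}(\gamma(\tau))}{\log\tau}\to\kappa(\gamma)\quad\text{as }\tau\to\infty.\tag{7}
$$
By Hölder's inequality, we also have
$$
D_a(\gamma)\le p^{1-1/q}\|\kappa(\gamma)\|_{\ell_q}.\tag{8}
$$

**Lemma B.2.** *In Lemma B.1, let $\Gamma=\prod_j\Gamma_{p_j}$ be a finite product, with $p_j\ge2$. Assume that $|\gamma|=0$ whenever all entries of $\gamma$ are rational constants. Assume also that, for some $R$,*
$$
\sum_jD_{\lfloor p_j/2\rfloor}(\gamma_j)\le R|\gamma|,\qquad\gamma=(\gamma_j)\in\Gamma.
$$
*Then there are random integers $\lambda_{ji}\ge0$, for $1\le i<p_j$, with the following properties.*

1. *Almost surely, $\sum_{j,i}\min\{i,p_j-i\}\,\lambda_{ji}\le R\Delta$.*
2. *If $a\in\Gamma$ is diagonal, with entries $t^{h_{ji}}$, then*
$$
d_{\rm TV}\big((\lambda_{ji})_{j,i},\ (\lambda_{ji}+h_{ji}-h_{j,i+1})_{j,i}\big)\le\sigma|a|/\Delta.
$$

*Proof.* Put $k_j=\lfloor p_j/2\rfloor$. The group $\Gamma$ acts on the free $\mathcal A$-module
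$$
W=\bigotimes_j\textstyle\bigwedge^{k_j}\mathcal A^{p_j}.
$$
Let $W_0$ be the $\mathcal O$-span of the standard basis. Let $\mathcal L$ be the set of $\mathcal O$-submodules lying between $t^{-N}W_0$ and $t^NW_0$ for some $N$. The group $\Gamma$ acts on $\mathcal L$. This set is countable, because $t^NW_0/t^{-N}W_0$ is a finite-dimensional vector space over $\mathbb Q$.

Define
$$
\Lambda=\sum_{\gamma\in\mathcal C}\gamma W_0.
$$
The entries of $\gamma$ acting on $W$ are products of minors, and have degree at most $R|\gamma|$. Hence
$$
W_0\subset\Lambda\subset t^{\lfloor R\Delta\rfloor}W_0.\tag{9}
$$
Each event $\{w\in\Lambda\}$ is a countable union of cylinder events, so $\Lambda$ is a random element of $\mathcal L$. Replacing $\mathcal C$ by $\gamma\mathcal C$ replaces $\Lambda$ by $\gamma\Lambda$, and so
$$
d_{\rm TV}(\Lambda,\gamma\Lambda)\le\sigma|\gamma|/\Delta.\tag{10}
$$

Let $T_{ji}$ be the $\mathcal A$-linear operator on $W$ that replaces $e_{i+1}$ by $e_i$ in the $j$-th factor of a basis element. It gives zero if $e_{i+1}$ is absent or $e_i$ is already present. For $f\in\mathcal A$, the matrix $I+fE_{i,i+1}$ in the $j$-th factor of $\Gamma$ acts on $W$ as $1+fT_{ji}$.

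By (10), the law of $\Lambda$ is invariant under the group $\{1+fT_{ji}:f\in\mathbb Q\}$, which is isomorphic to $(\mathbb Q,+)$. This group permutes the finitely many atoms of any given positive mass. Since it is divisible, it has no nontrivial finite quotient, and therefore it fixes every atom. The law of $\Lambda$ is purely atomic, so
$$
T_{ji}\Lambda\subset\Lambda\quad\text{almost surely}.\tag{11}
$$

For $M\in\mathcal L$, set
$$
\lambda_{ji}(M)=\max\{l\in\mathbb Z:t^lT_{ji}M\subset M\}.
$$
The maximum exists, because $T_{ji}\ne0$ and $M$ lies between two multiples of $W_0$. Let $\lambda_{ji}=\lambda_{ji}(\Lambda)$, which is nonnegative by (11). For diagonal $a$, we have $a^{-1}T_{ji}a=t^{h_{j,i+1}-h_{ji}}T_{ji}$. Thus
$$
\lambda_{ji}(aM)=\lambda_{ji}(M)+h_{ji}-h_{j,i+1},
$$
and the second property follows from (10).

For the first property, start from the basis element
$$
\bigotimes_je_{p_j-k_j+1}\wedge\dots\wedge e_{p_j}\in\Lambda.
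$$
In the $j$-th factor, for $h=1,\dots,k_j$ in turn, lower the $h$-th index from $p_j-k_j+h$ to $h$, one step at a time. This applies $T_{ji}$ exactly $\min\{i,p_j-i\}$ times, and ends at the basis element $w_+=\bigotimes_je_1\wedge\dots\wedge e_{k_j}$. Each operator $t^{\lambda_{ji}}T_{ji}$ preserves $\Lambda$. Hence $t^Nw_+\in\Lambda$ for $N=\sum_{j,i}\min\{i,p_j-i\}\lambda_{ji}$, and (9) gives $N\le R\Delta$. ∎

We shall use the following consequence of Lemma B.2. Fix $j$, $i$ and an integer $l\ge0$. Let $a$ be the diagonal element with $h_{ji}=-l$, $h_{j,i+1}=l$ and all other exponents zero. Since $\lambda_{ji}\ge0$, the second property gives $\mathbb P(\lambda_{ji}<2l)\le\sigma|a|/\Delta$. Therefore
$$
\sigma|a|/\Delta\le1/2\quad\Longrightarrow\quad\mathbb E\lambda_{ji}\ge l.\tag{12}
$$

**Proof of Proposition 3.4.** In each part, let $\sigma$ exceed the separation modulus of the space in question.

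For the first part, identify a tangent space with $\mathbb R^n$. Apply Lemma B.1 to $\Gamma=\mathbb Z^n$ with the Euclidean metric, taking $F_\nu(v)=\exp(v/\nu)$ and $\rho_\nu=1/\nu$. Let $\xi$ be a uniformly chosen point of $\mathcal C$, and let $l=\lfloor\Delta/2\sigma\rfloor$. Then $d_{\rm TV}(\xi,\xi+le_i)\le1/2$. The events $|\xi_i|<l/2$ and $|\xi_i+l|<l/2$ are disjoint, so $\mathbb P(|\xi_i|\ge l/2)\ge1/4$. Thus
$$
\Delta^2\ge\mathbb E|\xi|^2\ge nl^2/16.
$$
Letting $\Delta\to\infty$ gives $\sigma\ge\sqrt n/8$.

For the second part, take $\Gamma=\prod_j\Gamma_{p_j}$, $\rho_\nu=\nu$ and
$$
F_\nu(\gamma)=\big(\gamma_j(\tau_j)\gamma_j(\tau_j)^T\big)_j,\qquad\tau_j=\exp\big(\nu/(c_jp_j)\big).
$$
By (7), the rescaled distances converge to a left-invariant pseudometric with
$$
|\gamma|^2=\sum_jp_j^{-2}\|\kappa(\gamma_j)\|_{\ell_2}^2.
$$
By (8) and the Cauchy–Schwarz inequality, Lemma B.2 applies with $R=(\sum_jp_j^3)^{1/2}$.

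The element $a$ in (12) has length $\sqrt2\,l/p_j$. Hence $\mathbb E\lambda_{ji}\ge\lfloor p_j\Delta/3\sigma\rfloor$. We also have $\sum_i\min\{i,p-i\}=\lfloor p^2/4\rfloor\ge2p^2/9$ for $p\ge2$. Taking expectations in Lemma B.2 (1) yields
$$
\sum_j\frac{2p_j^2}9\Big\lfloor\frac{p_j\Delta}{3\sigma}\Big\rfloor\le R\Delta.
$$
Dividing by $\Delta$ and letting $\Delta\to\infty$, we obtain $\sigma\ge2R/27$. ∎

**Proof of Theorem 3.5 and Corollary 3.6.** By Proposition 2.1 (1), $X$ embeds isometrically in a product of $n_0$ lines and $k$ rescaled model spaces. By Propositions 3.2 and 3.3, this product satisfies Condition 3.1 with
$$
K^2\le C\Big(n_0+\sum_i(r_i^3+n_i)\Big).
$$
Proposition 3.2 (1) gives the upper bounds on $\mathrm{SEP}(X)$ and $e(X)$.

An irreducible root system of rank $r$ has at least $r(r+1)/2$ positive roots, so $r_i^2\le2n_i$. Hence $\sum_ir_i^3\le(2n)^{3/2}$, which gives the bound $Cn^{3/4}$. If all factors have rank one, then $\sum_ir_i^3\le n$.

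Conversely, Propositions 2.1 (2) and 3.4 give
$$
\mathrm{SEP}(X)\ge\max\Big\{\frac{\sqrt n}8,\ \frac2{27}\Big(\sum_{r_i\ge9}r_i^3\Big)^{1/2}\Big\}.
$$
The remaining factors satisfy $\sum_{r_i\le8}r_i^3\le64n$, and the lower bound follows. ∎

**Proof of Theorem 4.1.** For the upper bounds we may round $p$ up to a power of two, since $A\mapsto\mathrm{diag}(A,I)$ is isometric for every $d_q$. We have
$$
d_q\le p^{1/q}d_\infty,\qquad d_2\le p^{\max\{0,\,1/2-1/q\}}d_q.
$$
By Proposition 3.3 (1), $(\mathcal P_p,d_q)$ therefore satisfies Condition 3.1 with constant $Cp^{1+\max\{1/2,1/q\}}$. Proposition 3.2 gives both upper bounds.

For the lower bound, let $\sigma>\mathrm{SEP}(\mathcal P_p,d_q)$. Take $\Gamma=\Gamma_p$, $F_\nu(\gamma)=\gamma(e^\nu)\gamma(e^\nu)^T$ and $\rho_\nu=\nu$, so that $|\gamma|=\|\kappa(\gamma)\|_{\ell_q}$. By (8), Lemma B.2 applies with $R=p^{1-1/q}$, and gives
$$
\sum_i\min\{i,p-i\}\,\mathbb E\lambda_i\le p^{1-1/q}\Delta.\tag{13}
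$$
The element $a$ in (12) has length at most $2l$, so $\mathbb E\lambda_i\ge\lfloor\Delta/4\sigma\rfloor$. Letting $\Delta\to\infty$ in (13) yields $\sigma\ge p^{1+1/q}/18$. This suffices if $q\le2$ or $p<4$.

Suppose now that $p\ge4$. Let $\mathcal I$ be the set of odd integers in $[p/4,3p/4]$, and let $N=|\mathcal I|\ge p/8$. For signs $\epsilon\in\{-1,1\}^{\mathcal I}$, use the diagonal element with $h_i=\epsilon_i$ and $h_{i+1}=-\epsilon_i$ for $i\in\mathcal I$, and all other exponents zero. Writing $\lambda=(\lambda_i)_{i\in\mathcal I}$, Lemma B.2 (2) gives
$$
d_{\rm TV}(\lambda,\lambda+2\epsilon)\le\eta,\qquad\eta=\sigma p^{1/q}/\Delta.
$$
Put $L=\sqrt N/4\eta$, and define
$$
S_\epsilon(x)=N^{-1/2}\sum_{i\in\mathcal I}\epsilon_ie^{-x_i/L},\qquad f_\epsilon(x)=-\sin S_\epsilon(x).
$$
We keep $p$ and $\sigma$ fixed and let $\Delta\to\infty$, so that $L\to\infty$. Uniformly over vectors $x$ with nonnegative entries, Taylor's formula gives
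$$
f_\epsilon(x+2\epsilon)-f_\epsilon(x)=\frac{2\cos S_\epsilon(x)}{L\sqrt N}\sum_{i\in\mathcal I}e^{-x_i/L}+O(L^{-2}).
$$
At $x=\lambda$, the left-hand side has expectation at most $2\eta$. The average of $\cos S_\epsilon(x)$ over $\epsilon$ is at least $1/2$, because $\cos u\ge1-u^2/2$ and the average of $S_\epsilon(x)^2$ is at most one. Therefore
$$
\mathbb E\sum_{i\in\mathcal I}e^{-\lambda_i/L}\le2\eta L\sqrt N+O(L^{-1})=\frac N2+O(L^{-1}).
$$
Since $e^{-u}\ge1-u$, we deduce that $\sum_{i\in\mathcal I}\mathbb E\lambda_i\ge LN/2-O(1)$. Every $i\in\mathcal I$ has weight at least $p/4$ in (13), so
$$
\frac p4\cdot\frac{N^{3/2}\Delta}{8\sigma p^{1/q}}\le p^{1-1/q}\Delta+O(1).
$$
Hence $\sigma\ge N^{3/2}/32\ge p^{3/2}/C$, which completes the proof. ∎
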